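\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exam}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Str}{\Sigma_{\mathrm{tr}}}
\newcommand{\Stan}{\Sigma_{\mathrm{tan}}}

\begin{document}

\title[The Sard conjecture on Martinet surfaces]{On the Sard conjecture on Martinet surfaces: counterexamples and quasianalyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

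\begin{abstract}
The Sard conjecture on Martinet surfaces predicts that, for a bracket generating plane field on a 3-manifold, the singular curves issuing from one point sweep out a set of zero area. We show that this fails for a smooth plane field whose Martinet set is a pair of transversely crossing surfaces. We also find the exact regularity threshold: the conjecture holds in a Denjoy--Carleman class if and only if the class is quasianalytic. The positive half is proved, in its strong form, for plane fields definable in any o-minimal structure. Finally, the conjecture holds for every smooth plane field whose Martinet set is a manifold outside a set of zero length.
\end{abstract}

\maketitle

\section{Introduction}

A smooth plane field $\xi$ on a 3-manifold $M$ is {\em bracket generating} if the iterated brackets of its sections span $TM$. All plane fields in this note are assumed to have this property. Writing $\xi=\ker\alpha$ locally, the {\em Martinet set} $\Sigma=\{\alpha\wedge d\alpha=0\}$ is the closed set where the contact condition fails. A {\em singular path} is a Lipschitz path in $\Sigma$, defined on a compact interval, which is tangent to $\xi$ almost everywhere. An injective nonconstant singular path is a {\em singular arc}. Let $\X(p)$ consist of $p$ and the endpoints of all singular paths starting at $p$. This is the set of critical values of the endpoint map of $\xi$ based at $p$; see \cite[Proposition A.2]{BR}.

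The Sard conjecture of sub-Riemannian geometry asks that the critical values of the endpoint map have measure zero. In dimension three $\Sigma$ itself has zero volume, and the conjecture takes the following form \cite{BR}, \cite{BFPR}, where $\HH^s$ denotes Hausdorff measure:
\begin{equation}\label{eqn:sard}
\HH^2(\X(p))=0\quad\text{for every }p\in M.
\end{equation}
Its {\em strong} form asks that $\X(p)$ have Hausdorff dimension at most one.

Zelenko and Zhitomirskii \cite{ZZ} proved the strong form for generic plane fields. Belotto da Silva and Rifford \cite{BR} proved \eqref{eqn:sard} when $\Sigma$ is a smooth submanifold. Belotto da Silva, Figalli, Parusi\'nski and Rifford \cite{BFPR} proved the strong form for analytic plane fields. In higher dimensions, Lerario, Rizzi and Tiberio \cite{LRT} recently disproved the Sard conjecture with a smooth, non-analytic distribution on $\RR^4$, and Wang and Zelenko \cite{WZ} gave an equiregular example in dimension nine.

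Our purpose is to decide \eqref{eqn:sard}, and to find out how much regularity it requires of $\xi$ and of $\Sigma$. The first result concerns $\Sigma$. Let $\Sing(\Sigma)$ be the set of points of $\Sigma$ near which it is not a smooth submanifold.

\begin{theorem}\label{thm:smooth}
For smooth plane fields the following holds.
\begin{enumerate}
\item If $\HH^1(\Sing(\Sigma))=0$, then \eqref{eqn:sard} is true.
\item There is a smooth function $B$ such that the plane field on $\RR^3$ defined by
\begin{equation}\label{eqn:example}
\alpha=dz-\big(3y^2(z+B(x))-2y^3\big)\,dx
\end{equation}
violates \eqref{eqn:sard}. Its Martinet set is the union of the transverse surfaces $\{y=0\}$ and $\{y=z+B(x)\}$, and $\X(0)$ contains a strip $\RR\times\{0\}\times[0,\delta]$ with $\delta>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
One can take $B(x)=-e^{-1/(1000x)}\cos(2\pi/x)$ for $x>0$ and $B(x)=0$ for $x\le0$. Brackets of length at most four span the tangent space in \eqref{eqn:example}. This is optimal: if length three suffices, then $\Sigma$ is cut out transversely and \cite{BR} applies. Part (1) covers all Martinet sets with isolated singularities, which were treated in \cite{BR} under the assumption of analyticity.
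\end{remark}

The second result concerns the regularity of $\xi$. Given a sequence $1\le m_1\le m_2\le\cdots$, a smooth function $f$ belongs to the {\em Denjoy--Carleman class} $C^{\{m\}}$ if on each compact set there is a constant $C$ such that
$$|\p^\nu f|\le C^{j+1}\,j!\,m_1\cdots m_j\qquad\text{whenever }|\nu|=j\geq 0.$$
Thus $m_k=1$ gives the analytic functions, and $m_k=k^s$ with $s>0$ gives the Gevrey classes. The class is {\em quasianalytic} if its germs are determined by their Taylor series. By the Denjoy--Carleman theorem this happens exactly when $\sum 1/(km_k)=\infty$, for example when $m_k=\log(k+2)$. A plane field on an analytic manifold is of class $C^{\{m\}}$ if it has local defining forms with coefficients in $C^{\{m\}}$.

\begin{theorem}\label{thm:dichotomy}
The following are equivalent.
\begin{enumerate}
\item The class $C^{\{m\}}$ is quasianalytic.
\item Every plane field of class $C^{\{m\}}$ satisfies the strong form of \eqref{eqn:sard}.
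\item Every plane field of class $C^{\{m\}}$ satisfies \eqref{eqn:sard}.
\end{enumerate}
\end{theorem}

The positive half comes from a more general statement. Call $\xi$ {\em tame} if every point has a chart in which $\xi$ has a smooth defining form that is definable in some o-minimal expansion of the real field. Analytic plane fields are tame, and so are many with flat coefficients such as $e^{-1/x^2}$.

\begin{theorem}\label{thm:tame}
Let $\xi$ be tame, and give $M$ a complete Riemannian metric. For every $p\in M$ and $L>0$, the nonconstant singular paths of length at most $L$ starting at $p$ are all contained in one finite union of singular arcs. In particular $\X(p)$ has Hausdorff dimension at most one.
\end{theorem}

\begin{remark}
As in \cite{BFPR}, the main task is to exclude paths of finite length which converge to a point while changing sheets of $\Sigma$ infinitely often. In \cite{BFPR} this is done with resolution of singularities and a theorem of Speissegger on transition maps of analytic vector fields. We use neither. They are replaced by one estimate, Lemma \ref{lem:crossing}, which follows from Stokes' formula. The relation \eqref{eqn:eta} underlying our positive results is a form of the divergence bound discovered in \cite{BR}.
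\end{remark}

The note is arranged as follows. In Section \ref{sec:tame} we cut the Martinet set of a tame plane field into sectors and prove Theorem \ref{thm:tame}. In Section \ref{sec:smooth} we turn to smooth plane fields, treating first a small singular locus, then a normal crossing, and finally the non-quasianalytic classes.

\section{Singular paths of tame plane fields}\label{sec:tame}

\subsection{The Martinet set}\label{subsec:martinet}

In this subsection $\xi$ is any smooth plane field. We work in an open ball of $\RR^3$, with $\alpha$ defined near its closure, and write $\alpha\wedge d\alpha=h\,dx\wedge dy\wedge dz$. Choose a vector field $R$ with $\alpha(R)=1$ and put $\eta=-i_Rd\alpha$. Since $i_R(\alpha\wedge d\alpha)=d\alpha-\eta\wedge\alpha$, we have
\begin{equation}\label{eqn:eta}
d\alpha=\eta\wedge\alpha\qquad\text{at every point of }\Sigma.
\end{equation}
The bracket generating condition is used only through the following standard facts.

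\begin{lemma}\label{lem:bracket}
The function $h$ does not vanish to infinite order at any point. The set of points where a $C^2$ surface is tangent to $\xi$ has zero area.
\end{lemma}

\begin{proof}
If $X,Y$ is a frame of $\xi$, then $\alpha([X,Y])$ is a multiple of $h$. So if $h$ were flat at $q$, the vector fields $V$ with $\alpha(V)$ flat at $q$ would form a Lie algebra. This algebra contains the sections of $\xi$ and does not span $T_qM$, a contradiction.

Let $E$ be the tangency set of a surface given locally as a regular level $\{f=0\}$ of a $C^2$ function. Suppose that smooth vector fields $V,W$ are tangent to the surface at almost every point of $E$. The restrictions of $Vf$ and $Wf$ to the surface are $C^1$ and vanish almost everywhere on $E$, hence so do their differentials. Thus $[V,W]f=0$ almost everywhere on $E$. By induction all iterated brackets of $X$ and $Y$ are tangent to the surface almost everywhere on $E$, which forces $E$ to be null.
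\end{proof}

We will use two more elementary facts. First, the image of a singular path with distinct endpoints contains a singular arc with the same endpoints. Indeed a shortest singular path inside this compact set exists by the Arzel\`a--Ascoli theorem, and it is injective when parametrized by length.

Second, let $T\subset\RR^2$ be bounded by a rectifiable Jordan curve, let $\Psi:\overline T\to\RR^n$ be Lipschitz, and let $\beta$ be a smooth 1-form. Then Stokes' formula $\int_{\Psi\circ\p T}\beta=\int_T\Psi^\ast d\beta$ holds. This follows from Green's theorem by extending $\Psi$ to a Lipschitz map of the plane and mollifying.

\subsection{Branches and sectors}

For the rest of this section $\alpha$ is definable and $p=0\in\Sigma$. We use the monotonicity theorem, $C^2$ cell decomposition, and the fact that the frontier of a nonempty definable set has smaller dimension than the set; see \cite{vdD}. In particular, in a small punctured ball around $p$, a definable set of dimension at most one is a finite disjoint union of {\em branches}, that is, of definable $C^1$ arcs of finite length with one end tending to $p$. After shortening it, a branch is either everywhere tangent to $\xi$ or nowhere tangent to $\xi$. We call it {\em horizontal} or {\em transverse} accordingly.

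\begin{definition}\label{defn:sector}
A {\em sector} is a subset of $\Sigma$ which, in some linear coordinates centered at $p$, has the form $S=\Phi(D)$ with
$$D=\{0<u<u_0,\ a(u)<v<b(u)\},\qquad \Phi(u,v)=(u,v,\phi(u,v)),$$
where $a,b,\phi$ are definable and satisfy the following conditions:
\begin{enumerate}
\item $a,b$ are Lipschitz on $[0,u_0]$ and vanish at $0$, and the width $w=b-a$ is strictly increasing;
\item $\phi$ is Lipschitz on $\overline D$ and $C^2$ on $D$, and $\phi(0,0)=0$;
\item writing $\lambda=\Phi^\ast\alpha=P\,du+Q\,dv$, the function $Q$ has no zeros on $D$ and $P/Q$ is bounded.
\end{enumerate}
The images under $\Phi$ of the graphs of $a$ and $b$ over $(0,u_0)$ are the {\em edges} of $S$.
\end{definition}

Sectors are a variant of the L-regular cells of \cite{Kur}, adapted to $\xi$. We include the short proof that they exist.

\begin{lemma}\label{lem:decomp}
Near $p$, the set $\Sigma\setminus\{p\}$ is a disjoint union of finitely many sectors and finitely many branches, and the edges of the sectors are among these branches.
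\end{lemma}

\begin{proof}
By Lemma \ref{lem:bracket} we have $\dim\Sigma\le2$, and outside a definable set of dimension at most one $\Sigma$ is a $C^2$ surface transverse to $\xi$. Cover $\RR P^1$ by four closed arcs of length $\pi/4$. At each point of this surface, the tangent plane is a graph of slope at most $2$ over one of the three coordinate planes, and the projection of the line $T\Sigma\cap\xi$ to that plane belongs to one of the four arcs. Partition the surface into twelve definable sets accordingly, and decompose each into $C^2$ cells, listing the coordinates of the chosen plane first. No 2-cell contains a segment in the last coordinate direction. Hence $\Sigma$ is the disjoint union of a set of dimension at most one and finitely many graphs $\Gamma$ of $C^2$ functions with bounded gradient. Let $W$ be the union of the former set and all the frontiers $\overline\Gamma\setminus\Gamma$. Then $\dim W\le1$.

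Let $\Gamma$ be the graph of $\phi:\Omega\to\RR$. Cut the plane of $\Omega$ along $\p\Omega$, along the projection of $W$, and along four lines through the origin at successive angles $\pi/4$. Near the origin this leaves finitely many regions. Each is bounded by two branches, lies in a closed cone of angle $\pi/4$, and is either contained in $\Omega$ or disjoint from it.

Consider a region contained in $\Omega$. Two arcs of length $\pi/4$ do not cover $\RR P^1$. So there are linear coordinates $(u,v)$ on the plane such that the direction $\p_v$ belongs neither to the arc assigned to $\Gamma$ nor to the arc of directions of the cone. The first property gives condition (3). The second gives $|v|\le Cu$ on the cone, after a choice of sign for $u$. The bounding branches are then graphs of definable functions $a<b$ with $|a|,|b|\le Cu$. Their derivatives have limits at $0$ by monotonicity, and these limits are finite by the bound. Also $w$ is monotone near $0$, positive, and tends to $0$. This gives (1) for small $u_0$.

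Any two points of $D$ can be joined by following a curve $v=a(u)+\tau w(u)$, with $\tau\in(0,1)$ constant, and then a vertical segment. The length of this path is at most a constant times the distance between the points. So $\phi$ is Lipschitz on $D$ and extends to $\overline D$. If $\phi(0,0)\ne0$, this piece of $\Gamma$ stays away from $p$ and we discard it. Otherwise it is a sector.

These sectors are pairwise disjoint and avoid $W$. The rest of $\Sigma$ near $p$ has dimension at most one, so it consists of $p$ and finitely many branches. A point on an edge of a sector in $\Gamma$ lies either in $\Gamma$ above a cut, or in $\overline\Gamma\setminus\Gamma\subset W$. In both cases it lies in no sector, so each edge is one of the branches.
\end{proof}

\subsection{Singular arcs in a sector}

Fix a sector $S$. By \eqref{eqn:eta} and Definition \ref{defn:sector},
$$d\lambda=\Phi^\ast\eta\wedge\lambda=\kappa\,Q\,du\wedge dv,\qquad|\kappa|\le K,$$
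for some constant $K\geq1$. Decrease $u_0$ so that $Ku_0\le1/4$ and each edge is either horizontal or transverse along its whole length. Below, $C$ denotes various constants depending only on $S$, $\alpha$ and $\eta$. Note that a Jordan curve in $\overline D$ bounds a domain contained in $D$.

\begin{lemma}\label{lem:loop}
Let $T\subset D$ be bounded by a rectifiable Jordan curve, and let $c=\Phi\circ\p T$, parametrized by length. Then
\begin{equation}\label{eqn:mass}
\int_T|Q|\,du\,dv\le2u_0\int_c|\alpha|.
\end{equation}
Moreover $\alpha(\dot c)$ is positive on a set of positive measure and negative on a set of positive measure.
\end{lemma}

\begin{proof}
We have $d(u\lambda)=(1+u\kappa)Q\,du\wedge dv$, where $1+u\kappa\geq1/2$ and $Q$ has constant sign. So \eqref{eqn:mass} follows from Stokes' formula. If $\alpha(\dot c)$ did not change sign, we would get
$$\int_c|\alpha|=\Big|\int_Td\lambda\Big|\le K\int_T|Q|\,du\,dv\le\frac12\int_c|\alpha|.$$
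Then $\int_c|\alpha|=0$, and \eqref{eqn:mass} would contradict the fact that $Q$ has no zeros.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $Y_S$ be the set of points joined to $p$ by a singular path in $\overline S\cap\{u<u_0\}$. Then $u$ is injective on $Y_S$.
\end{lemma}

\begin{proof}
Suppose that two points of $Y_S$ lie on the same slice $I=\overline S\cap\{u=u_1\}$, where necessarily $u_1>0$. They are joined by a singular arc $\gamma$ in $\overline S$. The form $\alpha$ restricts to $Q\,dv$ on the interior of $I$, so $\gamma$ is not contained in $I$. A component of $\gamma\setminus I$, closed up by a subarc of $I$, is a Jordan curve along which $\alpha$ does not change sign. This contradicts Lemma \ref{lem:loop}.
\end{proof}

Next we measure how far a point of a branch is from $p$. For $q$ on a branch put
$$g(q)=\int_p^q\eta,\qquad\sigma(q)=\int_p^qe^{-g}\alpha,$$
both integrals being taken along the branch. The function $\sigma$ has no zeros on a transverse branch, and $\sigma(q)\to0$ as $q\to p$. It depends only on the branch, and not on a sector adjacent to it.

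\begin{lemma}[Crossing estimate]\label{lem:crossing}
Let $\gamma$ be a singular arc of length $\ell$ whose interior lies in $S$, and whose endpoints $q,q'$ lie in the union of $\{p\}$ and the edges of $S$. Then $q$ and $q'$ lie on different edges, both edges are transverse, and
\begin{equation}\label{eqn:crossing}
|\sigma(q)-\sigma(q')|\le C\ell\,\big(|\sigma(q)|+|\sigma(q')|\big).
\end{equation}
\end{lemma}

\begin{proof}
The two edges together with $p$ form an arc. Its portion between $q$ and $q'$ closes $\gamma$ up to a Jordan curve $c=\Phi\circ\p T$. The form $\alpha$ vanishes along $\gamma$, and along each edge it vanishes or has constant sign. By Lemma \ref{lem:loop}, the curve $c$ must contain pieces of both edges, and both must be transverse. So we may assume that $q$ is on the edge $v=a(u)$ and $q'$ is on the edge $v=b(u)$. Since $g$ is bounded, we also have
\begin{equation}\label{eqn:total}
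\int_c|\alpha|\le C\big(|\sigma(q)|+|\sigma(q')|\big).
\end{equation}

The Lipschitz functions $v-a(u)$ and $b(u)-v$ vanish at $q$ and $q'$ respectively, so their sum $w(u)$ is at most $C\ell$ along $\gamma$. The maximum of $u$ on $\overline T$ is attained on $\gamma$, and $w$ is increasing. Therefore
\begin{equation}\label{eqn:width}
w(u)\le C\ell\qquad\text{on }\overline T.
\end{equation}

We now construct a primitive of $\Phi^\ast\eta$ up to an error of the size of the width. Put $n(u)=\Phi(u,a(u))$, and define a Lipschitz function on $\overline D$ by
$$G(u,v)=g(n(u))+\eta_{n(u)}\big(\Phi(u,v)-n(u)\big).$$
The derivative of $g\circ n$ is $\eta_n(n')$. Hence, almost everywhere,
$$dG-\Phi^\ast\eta=(\eta_n-\eta_\Phi)(d\Phi)+\Big(\frac{d}{du}\eta_{n(u)}\Big)(\Phi-n)\,du.$$
Since $|\Phi-n|\le Cw(u)$, it follows from \eqref{eqn:width} that $|dG-\Phi^\ast\eta|\le C\ell$ on $T$. On the lower edge $G=g$. Along the upper edge the same calculation shows that the $u$-derivative of $G-g$ is at most $Cw(u)$ in absolute value. As $G-g$ vanishes at $p$, we get $|G-g|\le C\ell$ on the upper edge between $p$ and $q'$. Orienting $c$ suitably, we conclude that
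$$\Big|\sigma(q)-\sigma(q')-\int_ce^{-G}\alpha\Big|\le C\ell\int_c|\alpha|.$$
On the other hand $d(e^{-G}\lambda)=e^{-G}(\Phi^\ast\eta-dG)\wedge\lambda$ and $|\lambda|\le C|Q|$. By Stokes' formula and \eqref{eqn:mass},
$$\Big|\int_ce^{-G}\alpha\Big|\le C\ell\int_T|Q|\,du\,dv\le C\ell\int_c|\alpha|.$$
The last two inequalities and \eqref{eqn:total} give \eqref{eqn:crossing}.
\end{proof}

\subsection{Finiteness}

We can now describe all singular paths near $p$ that start at $p$.

\begin{prop}\label{prop:local}
There are a neighborhood $N$ of $p$ and finitely many singular arcs starting at $p$ whose union contains every nonconstant singular path in $N$ starting at $p$.
\end{prop}

\begin{proof}
Take the decomposition of Lemma \ref{lem:decomp}, with each sector shortened as above. Let $N_0$ be an open ball around $p$ so small that the decomposition is valid near $\overline N_0$, that $N_0$ meets each branch in an initial segment, and that $|u|<u_0$ on $\overline N_0$ for each sector. Let $Z$ be the union of $\{p\}$ and all the branches, and let $Z_0$ be the union of $\{p\}$ and the horizontal ones. Both are relatively closed in $N_0$.

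Let $\gamma:[0,L]\to N_0$ be a singular arc starting at $p$, parametrized by length. Call a subarc a {\em crossing} if its endpoints are in $Z$ and its interior misses $Z$. The interior of a crossing lies in a single sector. So by Lemma \ref{lem:crossing} every crossing joins two different transverse branches.

\begin{claim}\label{claim:transverse}
The arc $\gamma$ meets no transverse branch.
\end{claim}

We first finish the proof assuming the claim. It implies that there are no crossings, so $\gamma^{-1}(Z)$ is an interval $[0,s]$. By injectivity $\gamma((0,s])$ lies in one horizontal branch, and $\gamma((s,L])$ lies in one sector $S$. If both sets are nonempty, the branch is an edge of $S$. Thus $\gamma$ is contained either in the closure of a horizontal branch or in some $Y_S$.

For each $S$ with $Y_S\ne\{p\}$, choose a singular arc $\gamma_S\subset Y_S$ starting at $p$. By Lemma \ref{lem:unique} it contains all points of $Y_S$ near $p$. Every point other than $p$ on a singular path from $p$ is the endpoint of a singular arc from $p$ inside that path. So the arcs $\gamma_S$ and closed initial segments of the horizontal branches have the required property for a small $N\subset N_0$.

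\begin{proof}[Proof of Claim \ref{claim:transverse}]
Suppose that $\gamma(t_1)$ lies on a transverse branch. Let $t_\ast$ be the last time before $t_1$ at which $\gamma$ is in $Z_0$, and put
$$J=\{t\in(t_\ast,t_1]~|~\gamma(t)\in Z\}.$$
This set is closed in $(t_\ast,t_1]$. It is also discrete. Indeed, during a short time interval around $t\in J$ the arc meets $Z$ in only one branch, so it makes no crossing. If this interval contained two points of $J$, then $\gamma$ would run along a transverse branch between them, which is impossible. Finally $J$ has no least element, since that would produce a crossing with an endpoint in $Z_0$.

Therefore $J=\{t_1>t_2>\cdots\}$ with $t_k\to t_\ast$, and $\gamma|_{[t_{k+1},t_k]}$ is a crossing of length $\ell_k=t_k-t_{k+1}$. The points $q_k=\gamma(t_k)$ lie on transverse branches and converge to a point of $Z_0$, which can only be $p$. Hence $\sigma(q_k)\ne0$ and $\sigma(q_k)\to0$. There are finitely many sectors, so \eqref{eqn:crossing} gives
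$$|\sigma(q_{k+1})|\geq\frac{1-C\ell_k}{1+C\ell_k}\,|\sigma(q_k)|$$
with $C$ independent of $k$. Since $\sum\ell_k<\infty$, the product of these factors over all large $k$ is positive. This contradicts $\sigma(q_k)\to0$.
\end{proof}
The proposition is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
We may assume that $p\in\Sigma$. For two points of $\X(p)$, let $d$ be the infimum of the lengths of singular paths joining them. This is a length metric which dominates the Riemannian distance.

The metric $d$ is complete. Indeed a Cauchy sequence has a subsequence whose successive terms are joined by singular paths of summable lengths. Their concatenation has a limit point because $M$ is complete, and it extends to a singular path ending at that point because $\Sigma$ is closed.

By Proposition \ref{prop:local}, every point has a closed $d$-ball around it which is either a single point or contained in finitely many singular arcs. Singular arcs are $d$-compact, so $(\X(p),d)$ is locally compact. In a complete locally compact length space all closed balls are compact \cite[Section 2.5]{BBI}. Hence the closed $d$-ball of radius $L$ around $p$ is covered by finitely many of the small balls above, and the theorem follows.
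\end{proof}

\section{Singular paths of smooth plane fields}\label{sec:smooth}

\subsection{The case of a small singular locus}

We no longer assume that $\xi$ is tame. Let $\Sigma_2$ be the set of points near which $\Sigma$ is a smooth surface. Split it into the set $\Stan$ where it is tangent to $\xi$ and the set $\Str$ where it is transverse. The kernel of $\lambda=\alpha|_{\Sigma_2}$ defines a foliation of $\Str$. We write $\BB(q,r)$ for a Euclidean ball in a chart.

\begin{lemma}\label{lem:area}
Every point of $\Sigma$ is the center of a ball $V$ such that
\begin{equation}\label{eqn:area}
\HH^2(\Sigma_2\cap V\cap\BB(q,r))\le Cr^2\qquad\text{for all $q$ and $r$}.
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bracket}, $h$ vanishes to some finite order $k$ at the point. So there are three linearly independent directions in which the $k$-th derivative of $h$ is nonzero, and this persists on a small ball $V$. By Rolle's theorem, a line in one of these directions meets $\Sigma\cap V$ at most $k$ times. The area of a surface is bounded by a constant times the sum of the areas, counted with multiplicity, of its projections along the three directions.
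\end{proof}

The next proof is a length--area argument. For paths ending on $\Stan$ it recovers the theorem of \cite{BR} on smooth Martinet surfaces.

\begin{prop}\label{prop:small}
If $\HH^1(\Sing(\Sigma))=0$, then $\HH^2(\X(p))=0$ for every $p$.
\end{prop}

\begin{proof}
Put $F=\Sing(\Sigma)$. The set $\Sigma\setminus\Str$ consists of $F$, $\Stan$, and submanifolds of dimension at most one, so it is $\HH^2$-null by Lemma \ref{lem:bracket}. Suppose that $q\in\X(p)\cap\Str$ is not on a leaf through $p$. Following a singular arc from $q$ towards $p$, we find a half-leaf of finite length which converges to a point of $\Stan\cup F$. We must show that the leaves with such a half-leaf form a null set.

Cover $\Stan$ by countably many coordinate balls $V$ with $\overline V\cap\Sigma\subset\Sigma_2$, and for these put $E=V\cap\Stan$. Cover $F$ by countably many balls $V$ satisfying \eqref{eqn:area}, and for these put $E=V\cap F$. Using flow boxes, choose countably many compact arcs $\tau\subset\Str$ transverse to the foliation, such that every nontrivial segment of a leaf meets one of them.

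Fix $V$, $\tau$ and a side of $\tau$, and let $\gamma_q$ be the half-leaf leaving $q\in\tau$ on that side. Let $A\subset\tau$ be the Borel set of points $q$ such that $\gamma_q$ lies in $V$, has length at most $1$, does not return to $\tau$, and converges to a point of $E$. Each leaf in question passes through one of these countably many sets $A$: take a short terminal piece of the half-leaf, an arc $\tau$ meeting it, and the last intersection point. The union of the leaves through a null subset of $\tau$ is null. So it suffices to prove that $A$ is null in $\tau$.

Parametrize $\tau$ by length, and let $\Psi(q,s)$ be the point at distance $s$ along $\gamma_q$. Then $\Psi^\ast\alpha=f(q,s)\,dq$, and \eqref{eqn:eta} gives $\p_sf=\eta(\p_s\Psi)f$. Hence $0<|f(q,0)|\le C|f(q,s)|$ for $q\in A$. Since $\p_s\Psi$ is a unit vector in $\ker\lambda$, the function $|f|$ equals $|\lambda|$ times the Jacobian of $\Psi$. The half-leaves $\gamma_q$ with $q\in A$ are embedded and pairwise disjoint, because none returns to $\tau$. By the change of variables formula, every Borel function $\rho\geq0$ satisfies
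\begin{equation}\label{eqn:flux}
\int_A\Big(\int_{\gamma_q}\rho\,ds\Big)|f(q,0)|\,dq\le C\int_{\Str\cap V}\rho\,|\lambda|\,d\HH^2.
\end{equation}
By Fatou's lemma, it remains to find functions $\rho_\delta$ for which the right side tends to zero as $\delta\to0$, while $\liminf_{\delta\to0}\int_{\gamma_q}\rho_\delta\,ds>0$ for each $q\in A$.

If $E\subset\Stan$, let $\rho_\delta=1/\delta$ on $\{0<|\lambda|<\delta\}$ and $\rho_\delta=0$ elsewhere. The function $|\lambda|$ is Lipschitz along $\gamma_q$ and tends to zero at its end, which gives the lower bound. The right side of \eqref{eqn:flux} is at most $C\,\HH^2(\Str\cap V\cap\{|\lambda|<\delta\})$. These sets have finite area and decrease to the empty set, so this tends to zero.

If $E\subset F$, cover $E$ by balls $\BB(q_i,r_i)$ with $\sum r_i<\delta$, and put
$$\rho_\delta=\sum_ir_i^{-1}\,\mathbf 1_{\BB(q_i,2r_i)}.$$
Suppose that $\gamma_q$ is longer than $\delta$ and ends in $\BB(q_i,r_i)$. Its last segment of length $r_i$ lies in $\BB(q_i,2r_i)$, so $\int_{\gamma_q}\rho_\delta\,ds\geq1$. By \eqref{eqn:area}, the right side of \eqref{eqn:flux} is at most $C\sum r_i\le C\delta$.
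\end{proof}

\subsection{The case of a normal crossing}\label{subsec:crossing}

When $\Sing(\Sigma)$ contains curves, a singular path of finite length may have infinitely many opportunities to choose between two sheets. The next example shows the effect in its simplest form. The use of subsums of a series to produce an interval of critical values goes back to Kupka \cite{Kup}.

\begin{exam}\label{ex:simple}
For $k\geq1$ let $f_k\geq0$ be a translated and rescaled copy of a fixed bump function, supported in $[\frac1{k+1},\frac1k]$ and normalized by $\int f_k^3=2^{-k}$. The heights decay exponentially and the widths polynomially, so every subsum of $f=\sum f_k$ is smooth. The form
$$dz-\big(3y^2f(x)-2y^3\big)\,dx$$
has Martinet set $\{y=0\}\cup\{y=f(x)\}$, at whose points it equals $dz-y^3dx$. For every set $I$ of positive integers, the formulas $y=\sum_{k\in I}f_k(x)$ and $z=\int_0^xy^3\,dx$ define a singular arc from $0$ to $(1,0,\sum_{k\in I}2^{-k})$. Continuing parallel to the $x$-axis, we get $\X(0)\supset\RR\times\{0\}\times[0,1]$. So \eqref{eqn:sard} fails, and it fails even if one counts only smooth embedded singular curves.
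\end{exam}

The two sheets in Example \ref{ex:simple} have contact of infinite order. We now obtain the same effect from a transverse crossing. Write \eqref{eqn:example} as $\alpha=dz-H\,dx$, where $H=3y^2\zeta-2y^3$ and $\zeta=z+B(x)$. The plane field is spanned by $\p_y$ and $\p_x+H\p_z$. Bracketing the second field three times with the first gives $-12\p_z$, so $\xi$ is bracket generating for every $B$. The same calculation applies to Example \ref{ex:simple}. Moreover
$$\alpha\wedge d\alpha=6y(\zeta-y)\,dx\wedge dy\wedge dz.$$
Thus $\Sigma$ is the union of the transverse surfaces $\{y=0\}$ and $\{y=\zeta\}$, and $H=y^3$ on both.

To specify $B$, let $\theta:(0,\infty)\to(0,\infty)$ be a decreasing diffeomorphism such that $\omega=-\theta'$ satisfies
\begin{equation}\label{eqn:omega}
\omega(t)\text{ is nonincreasing and }t^2\omega(t)\text{ is nondecreasing}.
\end{equation}
Put $\epsilon=10^{-3}$, and define
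\begin{equation}\label{eqn:B}
B(\theta(t))=\beta(t):=-e^{-\epsilon t}\cos2\pi t,\qquad B(x)=0\text{ for }x\le0.
\end{equation}
For instance $\theta(t)=1/t$ satisfies \eqref{eqn:omega} and gives the smooth function mentioned in the introduction.

\begin{prop}\label{prop:example}
Suppose that \eqref{eqn:omega} holds and that the function $B$ in \eqref{eqn:B} is smooth. Then $\X(0)\supset\RR\times\{0\}\times[0,\delta]$ for some $\delta>0$.
\end{prop}

\begin{proof}
We construct singular paths backwards, as graphs over $x=\theta(t)$ with $t\to\infty$. Such a graph in $\Sigma$ is tangent to $\xi$ if
\begin{equation}\label{eqn:ode}
\dot z=-\omega(t)\,y^3.
\end{equation}
On each interval $[k,k+1]$ we will use one of the two rules
$$y=0\qquad\text{or}\qquad y=\max(z+\beta(t),0).$$
Both keep the path in $\Sigma$.

Put $s_k=\omega(k)e^{-3\epsilon k}$. By \eqref{eqn:omega} we have $s_k/s_{k+1}\le(1+1/k)^2e^{3\epsilon}$, and $e^{3\epsilon}<97/96$. So there is an integer $k_0\geq1$ such that
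$$s_k\le\tfrac{97}{96}\,s_{k+1}\quad\text{and}\quad4s_k\le\tfrac14e^{-\epsilon k}\qquad\text{for all }k\geq k_0.$$
Start from any value $z(k_0)\in[0,4s_{k_0}]$. We show by induction that the rules can be chosen so that
\begin{equation}\label{eqn:trap}
0\le z(k)\le4s_k\qquad\text{for all integers }k\geq k_0.
\end{equation}
Note that \eqref{eqn:trap} gives $z(k)+\beta(k)<0$. Hence both rules give $y(k)=0$, and $y$ is continuous.

If $z(k)\le2s_k$, use the first rule. Then $z(k+1)=z(k)\le4s_{k+1}$.

If $z(k)>2s_k$, use the second rule. The solution of \eqref{eqn:ode} is nonincreasing, so $y\le\frac54e^{-\epsilon k}$ and $|\dot z|\le\frac{125}{64}s_k\le2s_k$. Therefore the solution exists and stays positive on $[k,k+1]$. On the middle third of this interval we have $y\geq\beta\geq\frac12e^{-\epsilon(k+1)}$. It follows that
$$z(k+1)\le4s_k-\tfrac1{24}s_{k+1}\le\tfrac{97}{24}s_{k+1}-\tfrac1{24}s_{k+1}=4s_{k+1}.$$

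This proves \eqref{eqn:trap}, so the path tends to the origin. As a function of $x\in(0,\theta(k_0)]$, the coordinate $z$ has the bounded derivative $y^3$, and hence $\zeta$ is Lipschitz. The continuous function $y$ equals $0$ or $\max(\zeta,0)$ on each of the successive intervals, so it is Lipschitz too. We have obtained a singular path from $0$ to $(\theta(k_0),0,z(k_0))$. The lines in $\{y=0\}$ parallel to the $x$-axis are singular, so we can take $\delta=4s_{k_0}$.
\end{proof}

Theorem \ref{thm:smooth} now follows from Proposition \ref{prop:small} and from Proposition \ref{prop:example} with $\theta(t)=1/t$.

\subsection{The case of Denjoy--Carleman classes}

It remains to choose $\theta$ so that $B$ lies in a prescribed non-quasianalytic class.

\begin{lemma}\label{lem:carleman}
Suppose that $\sum_{k\geq1}1/(km_k)<\infty$. Put $m_0=1$ and
$$\theta(t)=\sum_{k=0}^\infty\frac1{m_k(k+t)}.$$
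Then $\theta$ is a decreasing diffeomorphism of $(0,\infty)$ satisfying \eqref{eqn:omega}, and the function $B$ in \eqref{eqn:B} belongs to $C^{\{m\}}$.
\end{lemma}

\begin{proof}
The series converges locally uniformly in the right half-plane. On the positive axis its sum tends to $\infty$ as $t\to0$, and to $0$ as $t\to\infty$ by dominated convergence. We have $\omega(t)=\sum m_k^{-1}(k+t)^{-2}>0$, and \eqref{eqn:omega} holds term by term.

On the convex sector $\{|\arg\tau|<\pi/4\}$ of the complex plane, each $(k+\tau)^{-2}$ has positive real part. So $\operatorname{Re}\theta'<0$ there, and integration along segments shows that $\theta$ is injective on this sector. Fix $t>0$. The disk $\{|\tau-t|<\epsilon t/16\}$ lies in the sector. By the Koebe one-quarter theorem its image contains the disk with center $\theta(t)$ and radius
$$r=\epsilon\,t\,\omega(t)/64.$$
On the first disk we have
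$$|\beta(\tau)|\le\exp\big(-\epsilon\operatorname{Re}\tau+2\pi|\operatorname{Im}\tau|\big)\le e^{-\epsilon t/2}.$$
Cauchy's inequalities for $\beta\circ\theta^{-1}$ give
\begin{equation}\label{eqn:cauchy}
|B^{(j)}(\theta(t))|\le j!\,r^{-j}e^{-\epsilon t/2}.
\end{equation}

Since the sequence $m_k$ is nondecreasing, for every $i\geq1$ we have
$$t\,\omega(t)\geq\frac t{m_i}\sum_{k=0}^{i-1}\frac1{(k+t)^2}\geq\frac t{m_i}\int_0^i\frac{ds}{(s+t)^2}=\frac1{m_i(1+t/i)}.$$
Let $n=\lceil\epsilon t/4\rceil$. Then $1+t/i\le(4/\epsilon)(1+n/i)$, and so
$$r^{-1}\le256\,\epsilon^{-2}\,m_i\,(1+n/i).$$
Multiply these inequalities for $i=1,\dots,j$, and use
$$\prod_{i=1}^j\Big(1+\frac ni\Big)=\binom{n+j}j\le2^{n+j}\le2^{j+1}e^{\epsilon t/4}.$$
Together with \eqref{eqn:cauchy} this yields
$$|B^{(j)}(\theta(t))|\le2\,(512\,\epsilon^{-2})^j\,j!\,m_1\cdots m_j\,e^{-\epsilon t/4}$$
for all $t>0$ and $j\geq0$. In particular every derivative of $B$ tends to zero as $x\to0^+$. Hence $B$ is smooth on $\RR$, and the same bound shows that $B\in C^{\{m\}}$.
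\end{proof}

For the other direction we use the following result, stated in our notation.

\begin{theorem}[Rolin--Speissegger--Wilkie \cite{RSW}]\label{thm:RSW}
Let $1\le m_1\le m_2\le\cdots$ satisfy $\sum1/(km_k)=\infty$. Then there is an o-minimal expansion of the real field in which, for every $n$, the restriction to $[-1,1]^n$ of every function of class $C^{\{m\}}$ near that cube is definable.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
If the class is quasianalytic, then its plane fields are tame by Theorem \ref{thm:RSW}, applied in rescaled charts. So (1) implies (2) by Theorem \ref{thm:tame}. Clearly (2) implies (3). If the class is not quasianalytic, take $B$ from Lemma \ref{lem:carleman}. The coefficient of \eqref{eqn:example} is a polynomial plus $3y^2B(x)$, so it belongs to $C^{\{m\}}$, and (3) fails by Proposition \ref{prop:example}.
\end{proof}

\begin{thebibliography}{BFPR}

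\bibitem[BFPR]{BFPR} A. Belotto da Silva, A. Figalli, A. Parusi\'nski and L. Rifford, \emph{Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3}, Invent. Math. \textbf{229} (2022), 395--448.

\bibitem[BR]{BR} A. Belotto da Silva and L. Rifford, \emph{The Sard conjecture on Martinet surfaces}, Duke Math. J. \textbf{167} (2018), 1433--1471.

\bibitem[BBI]{BBI} D. Burago, Yu. Burago and S. Ivanov, \emph{A course in metric geometry}, Graduate Studies in Mathematics 33, Amer. Math. Soc., 2001.

\bibitem[vdD]{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, London Math. Soc. Lecture Note Series 248, Cambridge Univ. Press, 1998.

\bibitem[Kup]{Kup} I. Kupka, \emph{Counterexample to the Morse--Sard theorem in the case of infinite-dimensional manifolds}, Proc. Amer. Math. Soc. \textbf{16} (1965), 954--957.

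\bibitem[Kur]{Kur} K. Kurdyka, \emph{On a subanalytic stratification satisfying a Whitney property with exponent 1}, Real algebraic geometry (Rennes, 1991), Lecture Notes in Math. 1524, Springer, 1992, 316--322.

\bibitem[LRT]{LRT} A. Lerario, L. Rizzi and D. Tiberio, \emph{A sub-Riemannian endpoint map with no regular values}, arXiv:2609.05991.

\bibitem[RSW]{RSW} J.-P. Rolin, P. Speissegger and A. J. Wilkie, \emph{Quasianalytic Denjoy--Carleman classes and o-minimality}, J. Amer. Math. Soc. \textbf{16} (2003), 751--777.

\bibitem[WZ]{WZ} B. Wang and I. Zelenko, \emph{An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps}, arXiv:2610.24080.

\bibitem[ZZ]{ZZ} I. Zelenko and M. Zhitomirskii, \emph{Rigid paths of generic 2-distributions on 3-manifolds}, Duke Math. J. \textbf{79} (1995), 281--307.

\end{thebibliography}

\end{document}
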